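# Global stability of Couette flow in two-dimensional ideal magnetohydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the incompressible MHD equations on $\mathbb T\times\mathbb R$, without viscosity or resistivity, near Couette flow in a uniform parallel field of any nonzero strength. We prove that small Gevrey perturbations give global smooth solutions whenever the initial field is an area-preserving rearrangement of the uniform one. This includes every small Gevrey perturbation of the velocity alone. The vertical components decay like $1/t$, and the flow map scatters to free Alfvén waves. Every such non-shear velocity perturbation makes the vorticity–current pair grow linearly for all time. For general magnetic perturbations of size $\varepsilon$ with zero horizontal mean, we prove stability up to time $c\varepsilon^{-2}$.

## 1. Introduction

Consider, on $\mathbb T\times\mathbb R$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$,
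$$
\partial_tV+V\cdot\nabla V+\nabla P=B\cdot\nabla B,\qquad \partial_tB+V\cdot\nabla B=B\cdot\nabla V,\qquad \operatorname{div}V=\operatorname{div}B=0, \tag{1}
$$
near the steady state $(ye_1,\alpha e_1)$, where $\alpha\ne0$.

### Previous results

Global solutions of ideal MHD near a uniform field at rest are known for localized data in the whole space [2, 4, 6, 14]. There the two families of Alfvén waves separate. On closed field lines they interact forever.

Near Couette flow, global stability is known for the Euler equations (Bedrossian–Masmoudi [3]) and for MHD with dissipation. Zhao–Zi [16] treat the resistive inviscid case. With viscosity and resistivity $\nu$, the best Sobolev threshold is $\nu^{1/3}$ (Knobel [8] up to a logarithm, and Wu–Yu–Zhu [15]).

For the ideal system (1), damping and growth for all time have been proved for the linearized equations by Liang–Wu–Zhai [11] and Li [10], who also proves linear scattering. To my knowledge, the best nonlinear result is Knobel's [7]: perturbations of size $\varepsilon$ in Gevrey class $1/s$, $s>1/2$, are stable up to time $c\varepsilon^{-1}$. That time scale is expected in [7] to be optimal, because the vorticity perturbation then reaches size one.

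### New results

Write $\xi=(k,\eta)\in\mathbb Z\times\mathbb R$ and $\|g\|_{\mathcal G^{R,s}}=\|e^{R|\xi|^s}\hat g\|_{L^2}$. We describe the data through an area-preserving diffeomorphism $X_0=\mathrm{id}+\mathcal X_0$ of the labels $(a,b)\in\mathbb T\times\mathbb R$:
$$
B_{in}\circ X_0=\alpha_0(b)\,\partial_aX_0,\qquad V_{in}\circ X_0=be_1+\mathcal X_1,\qquad \operatorname{div}V_{in}=0. \tag{2}
$$
The data are *isomagnetic* if $\alpha_0\equiv\alpha$. This holds for any field obtained from $\alpha e_1$ by moving a perfectly conducting fluid. The choice $X_0=\mathrm{id}$ gives $B_{in}=\alpha e_1$ with an arbitrary velocity perturbation.

Let $X(t)$ be the flow of $V$ with $X(0)=X_0$, and write
$$
X=(X^1,X^2)=(a+tb,\,b)+\mathcal X,\qquad \mathcal X=(f,Y).
$$
Fix $\alpha\neq0$, $R>0$ and $2/3<r<s_0\le1$. All constants may depend on these.

**Theorem 1 (global stability).** There is $\varepsilon_0>0$ such that isomagnetic data with $\varepsilon=\|(\mathcal X_0,\mathcal X_1)\|_{\mathcal G^{R,s_0}}\le\varepsilon_0$ have a unique global smooth solution, with the following properties.

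1. *Inviscid damping.* In $L^2\cap L^\infty$, for all $t\geq 0$,
$$
\|(V_1-y,B_1-\alpha)\|+\langle t\rangle\|(V_2,B_2)\|+\langle t\rangle^2\|\partial_yP\|+\langle t\rangle^3\|\partial_xP\|\le C\varepsilon. \tag{3}
$$
2. *Scattering.* There is a free wave $f_\infty=t\,u_\infty(b)+f_+(a+\alpha t,b)+f_-(a-\alpha t,b)$ such that, in $\mathcal G^{1/4,r}$,
$$
\langle t\rangle\|(f-f_\infty,Y)\|+\langle t\rangle^2\|\partial_{t,a}(f-f_\infty)\|\le C\varepsilon .
$$
3. *Growth.* There is $\mathfrak c\ge0$ with $\|(\operatorname{curl}V+1,\operatorname{curl}B)\|_{L^2}=\mathfrak c\,t+O(\varepsilon)$. Suppose $\int_{\mathbb T}\mathcal X_1\cdot\partial_a\mathcal X_0\,da\equiv0$, for example $X_0=\mathrm{id}$. Then $\mathfrak c>0$ unless the solution is a steady shear flow.

**Theorem 2 (general magnetic perturbations).** Let $V_{in},B_{in}$ be divergence free, with $\varepsilon=\|(V_{in}-ye_1,B_{in}-\alpha e_1)\|_{\mathcal G^{R,s_0}}$ small and $\int_{\mathbb T}(B_{in}-\alpha e_1)\,dx\equiv0$. Then the solution is smooth and satisfies (3) for $0\le t\le c\varepsilon^{-2}$.

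So for these data there is no breakdown at time $\varepsilon^{-1}$. I do not prove global existence for non-isomagnetic data, and I do not cover the range $1/2<s_0\le2/3$ allowed in [7].

### Method

The key idea of [7] is to replace the velocity perturbation $v$ by $\tilde v=v+\alpha^{-1}\partial_x^{-1}B_2\,e_1$. This removes the shear terms from the linearized equations, at the price of the divergence condition. The field $\tilde v$ is the material derivative of the fluid displacement, in the sense of Frieman–Rotenberg [5].

We make the same change of unknown around the nonlinear solution itself. The growing gradients of $V$ and $B$ then disappear from the linearized equation, which becomes a wave equation with a divergence constraint. Section 3 shows that it amplifies frequency $\lambda$ by at most $\exp(C\lambda^{2/3})$ on each dyadic time interval. Low frequencies are controlled directly in Lagrangian coordinates.

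We also use field-aligned labels as in [12], the mean-flow coordinates of [3], a ghost weight in the spirit of [1, 3], and a cross-helicity symmetrizer like Trakhinin's for current-vortex sheets [13].

## 2. Preliminaries

### 2.1 Gevrey calculus

Call $\psi:[0,\infty)\to[0,\infty)$ *admissible* if $\psi(0)=0$, $\psi$ is nondecreasing, and $\psi(\nu)/\nu$ is nonincreasing. Then $\psi$ is subadditive, and
$$
\nu'|\psi(\nu)-\psi(\nu')|\le|\nu-\nu'|\,\psi(\nu'). \tag{4}
$$
Put $\psi_\xi=\psi(\langle\xi\rangle)$, $\mathsf A(\xi)=\langle\xi\rangle^4e^{\psi_\xi}$, and
$$
\|g\|_\psi=\|\mathsf A\hat g\|_2,\qquad |g|_\psi=\|\psi_\xi^{1/2}\mathsf A\hat g\|_2 .
$$
The first is an algebra norm up to a universal constant. For a positive function $\varrho(t)$,
$$
\tfrac{d}{dt}\|g\|_{\varrho\psi}^2=2\langle g_t,g\rangle_{\varrho\psi}+2(\dot\varrho/\varrho)|g|_{\varrho\psi}^2. \tag{5}
$$

**Lemma 3.** The following hold, with constants depending only on an upper bound for $\psi(1)$.

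(a) $|\langle v\cdot\nabla g,g\rangle_\psi|\lesssim\|v\|_{H^6}\|g\|_\psi^2+(\|v\|_\psi|g|_\psi+|v|_\psi\|g\|_\psi)|g|_\psi$.

(b) If $\partial_\vartheta g+v\cdot\nabla g=0$ and $\mathfrak v=\int_0^1\|\langle\nabla\rangle^2v\|_\psi\,d\vartheta$, then $\|g(1)\|_{e^{-C\mathfrak v}\psi}\le e^{C\mathfrak v}\|g(0)\|_\psi$.

(c) If $\|\langle\nabla\rangle^3\zeta\|_\psi$ is small, then composition with $\mathrm{id}+\zeta$, or with its inverse, is the solution operator of an equation as in (b), with $\mathfrak v\lesssim\|\langle\nabla\rangle^3\zeta\|_\psi$.

*Proof.* (a) After integrating $\langle v\cdot\nabla\mathsf Ag,\mathsf Ag\rangle$ by parts, we must bound $|\xi'|\,|\mathsf A(\xi)-\mathsf A(\xi')|$. The difference of the polynomial factors contributes at most $C\langle\xi-\xi'\rangle^4\mathsf A(\xi')$.

The rest is at most $\langle\xi\rangle^4|\xi'|\,|\psi_\xi-\psi_{\xi'}|\,e^{\psi_{\xi'}+\psi_{\xi-\xi'}}$. By (4) and admissibility, this is bounded by a constant times
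$$
(\psi_\xi\psi_{\xi'})^{1/2}\mathsf A(\xi')\,|\xi-\xi'|e^{\psi_{\xi-\xi'}}\quad\text{if }|\xi-\xi'|\le|\xi'|/2,
$$
and by a constant times $(\psi_\xi\psi_{\xi-\xi'})^{1/2}\mathsf A(\xi-\xi')\,|\xi'|e^{\psi_{\xi'}}$ otherwise. Apply Young's inequality.

(b) Use (a) and (5) with $\dot\varrho/\varrho=-C\|\langle\nabla\rangle^2v\|_\psi$.

(c) The function $g\circ(\mathrm{id}+\vartheta\zeta)$ solves the transport equation with $v=-(I+\vartheta D\zeta)^{-1}\zeta$. Run it forward or backward. ∎

### 2.2 Lagrangian equations

Let $\{g,h\}=g_ah_b-g_bh_a$, and let a bar denote the average in $a$. In labels, $\partial_x=\{\cdot,X^2\}$ and $\partial_y=\{X^1,\cdot\}$. The induction equation gives $B\circ X=\alpha_0X_a$. Set
$$
D_\pm=\partial_t\pm\alpha_0(b)\partial_a,\qquad \Box=D_+D_-,\qquad p=P\circ X .
$$
The operators $D_\pm$ commute and are derivations of the bracket. System (1) becomes
$$
F:=\Box X=\Box\mathcal X=-\big(\{p,X^2\},\{X^1,p\}\big),\qquad \{X^1,X^2\}=1. \tag{6}
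$$
With $S=\sum_\pm\{D_\pm X^1,D_\mp Y\}$, we have
$$
\{X^1,Y\}=-f_a,\qquad \overline{X^1_aY}=0, \tag{7}
$$
$$
\{X^1,F_1\}=-\{X^2,F_2\},\qquad \overline{X^1_aF_1}=\overline{Y\partial_aF_2}, \tag{8}
$$
$$
\{X^1,F_2\}=\{X^2,F_1\}-S,\qquad \overline{X^1_aF_2}=-\overline{Y\partial_aF_1}-\sum_\pm\overline{D_\pm Y\,\partial_aD_\mp f}. \tag{9}
$$
The first identity in (7) is the constraint. Its average says $\partial_b\overline{X^1_aY}=0$, and $\overline{X^1_aY}\in L^2$, which gives the second. The identities (8) follow from $X_a\cdot F=-p_a$ and $X_b\cdot F=-p_b$. We get (9) by applying $\Box$ to $\{X^1,X^2\}$ and to $X^1_aY$. In particular $(\Delta P)\circ X=S$.

### 2.3 Local theory

Let $\nabla_t=(\partial_1,\partial_2)=(\partial_x,\partial_y-t\partial_x)$. In the coordinates $(x-ty,y)$, the fields $z^\pm=(V-ye_1)\pm(B-\alpha e_1)$ solve
$$
\partial_tz^\pm\mp\alpha\partial_xz^\pm+z^\mp\cdot\nabla_tz^\pm+z_2^\mp e_1+\nabla_tP=0,\qquad\nabla_t\cdot z^\pm=0 .
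$$
The classical energy method gives a unique maximal solution in $\bigcap_nH^n$, which continues while $\nabla z^\pm$ stays bounded. For data of small size $\varepsilon$, it exists on any fixed time interval and is $O(\varepsilon)$ in $H^6$ there.

Gevrey regularity persists, as in [9]. Take $\psi=\min(R\nu^{s_0}/2,N)$. The pressure drops out of the energy identity, and Lemma 3(a) gives
$$
\tfrac d{dt}\|z\|_{\varrho\psi}^2\le C(t)(1+\|z\|_{H^6})\|z\|^2_{\varrho\psi}+\big(2\dot\varrho/\varrho+C(t)\|z\|_{\varrho\psi}\big)|z|_{\varrho\psi}^2 .
$$
Let $Z(t)$ be the Gronwall bound produced by the first term, and choose $\dot\varrho/\varrho=-C(t)Z(t)$. Then $\|z\|_{\varrho\psi}\le Z$ uniformly in $N$.

The map $(X^1-tX^2,X^2)$ is the flow of $(v_1-tv_2,v_2)$, where $v=(z^++z^-)/2$. By Lemma 3(b,c), on each compact interval of existence $\mathcal X,\mathcal X_t,F$ are bounded in $\mathcal G^{R',s_0}$ for some $R'>0$. On a fixed interval and for small $\varepsilon$, the bound is $O(\varepsilon)$ and $R'$ is independent of $\varepsilon$.

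## 3. The estimate for the displacement

In this section $\|\cdot\|$ is the $L^2$ norm.

**Proposition 4.** Fix $\beta>0$. Let $T\ge2$, $\lambda\ge T^\beta$ and $0<\tau\le3$. Let $\psi\ge\nu^r/3$ be admissible, and let $A>0$ be an even Fourier multiplier with
$$
|\log A(\xi)-\log A(\xi')|\le\min\{\tau|\xi-\xi'|,\ \tfrac14\psi(|\xi-\xi'|)\}. \tag{10}
$$
On $[T,2T]$ let $D_\pm=\partial_t\pm\alpha\partial_x+w_\pm\cdot\nabla$. Let $g_\pm$ and $G=G(y)$ be diagonal matrix functions and $\mathcal V$ a matrix function. Assume that $D_++g_+$ and $D_-+g_-$ commute, and that
$$
G-I,\qquad T\partial_t^j(w_\pm,g_\pm)\ (j=0,1),\qquad T\mathcal V_{22},\qquad T^2(\mathcal V_{11},\mathcal V_{12},\mathcal V_{21})
$$
have $\|\cdot\|_{\psi/2}$ norm at most $\varepsilon_2$. Suppose $h,q$ have Fourier support in $\lambda/2\le|\xi|\le4\lambda$ and
$$
(D_++g_+)(D_-+g_-)h+G^{-1}\nabla_tq+\mathcal Vh=\mathcal R,\qquad\nabla_t\cdot h=0. \tag{11}
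$$
If $\varepsilon_2$ is small, then
$$
\sup_{[T,2T]}\|A(h,h_t)\|\le e^{C\lambda^{2/3}+C\sqrt{\varepsilon_2}\,\tau\lambda}\Big(\|A(h,h_t)(T)\|+\sup_{[T,2T]}\|A\mathcal R\|\Big).
$$
The constant $C$ and the smallness threshold depend only on $\alpha,r,\beta$.

*Proof.* **Step 1: weights.** Set
$$
\kappa=\lambda/T,\qquad \gamma_0=(\lambda^{2/3}+\sqrt{\varepsilon_2}\,\tau\lambda)/T .
$$
Then $1/T\le\min(\kappa,\gamma_0)$, $\ \kappa/T\le\gamma_0^2$ and $\sqrt{\varepsilon_2}\,\tau\le\gamma_0/\kappa$. Define the resonant wavenumbers and the distance to resonance by
$$
\mathcal K=\{k\in\mathbb Z:\kappa/20\le|k|\le16\kappa\},\qquad d(t,\eta)=\min_{k\in\mathcal K}|\eta-kt|,
$$
with $d=\infty$ if $\mathcal K=\emptyset$. Put
$$
n(t,\xi)=\frac{|k|}{|(k,\eta-kt)|},\qquad \Sigma_1=\frac\kappa T+\frac{\kappa^2}{\kappa+d}.
$$
Let $\mathcal A=\{\lambda/4\le|\xi|\le8\lambda\}$. On $\mathcal A$ we have $|\eta-kt|\ge\lambda/8$ if $|k|<\kappa/20$, and $|\eta-kt|\ge|k|T/2$ if $|k|>16\kappa$. Hence, on $\mathcal A$,
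$$
n\lesssim1/T\ \text{ if }k\notin\mathcal K,\qquad n\lesssim\kappa,\qquad \kappa n\lesssim\Sigma_1. \tag{12}
$$

Define multipliers $\chi(t,\eta)$ and $m(t,\eta)$ as follows.

- If $\gamma_0\ge1$, take $\chi=1$ and $m=0$.
- If $\gamma_0<1$ and $\mathcal K=\emptyset$, take $\chi=m=0$.
- Otherwise take $\chi=\kappa^2/(\kappa^2+d)$ and
$$
m=\sum_{k\in\mathcal K}\int_{-\infty}^t\Gamma(\eta-kt')\,dt',\qquad\Gamma(z)=\kappa\big((\kappa^2+|z|)^{-1/2}-(\kappa^2+T/2)^{-1/2}\big)_+ .
$$

Let $\gamma=\gamma_0+\partial_tm$ and $\gamma_1=\min(1,\gamma)$. In all cases,
$$
0\le m\lesssim\lambda^{2/3},\qquad|m(\eta)-m(\eta')|\lesssim\langle\eta-\eta'\rangle^{2/3},\qquad\kappa|\partial_\eta m|\lesssim\gamma, \tag{13}
$$
$$
|\partial_t\gamma|+\kappa|\partial_\eta\gamma|\lesssim\gamma^2,\qquad\chi+|\partial_t\chi|+\kappa|\partial_\eta\chi|\lesssim\gamma, \tag{14}
$$
$$
\Sigma_1\lesssim\kappa\gamma_1,\qquad\Sigma_1\lesssim\langle\kappa\rangle\gamma_1^2,\qquad(1-\chi)\Sigma_1\lesssim\gamma_1^2. \tag{15}
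$$

Only the third case needs proof. There $\kappa\ge1/16$ and $\lambda\le T^{3/2}$. The functions $\Gamma(\eta-kt)$ have essentially disjoint supports, so $\gamma=\gamma_0+\Gamma(d)\approx\gamma_0+\sqrt\chi$. Differentiation gives (14). The inequalities $\kappa/(\kappa+d)\le16\chi$ and $(1-\chi)\kappa^2/(\kappa+d)\le\chi$ give (15).

For (13), note that $m\lesssim\|\Gamma\|_{L^1}\lesssim\kappa T^{1/2}\le\lambda^{2/3}$ and $|\partial_\eta m|\lesssim\Gamma(d)/\kappa\le d^{-1/2}$. Thus $m$ varies by at most $C(\nu^{1/2}+\nu T^{-1/2})$ on an interval of length $\nu$. This is $\lesssim\langle\nu\rangle^{2/3}$ if $\nu\le\lambda$. For $\nu>\lambda$, use the bound on $m$.

**Step 2: conjugation.** A positive weight $\varpi$ is *temperate* if $\varpi(\xi)\lesssim\langle\xi-\xi'\rangle^N\varpi(\xi')$ for a fixed $N$. The weights used below are temperate and lie between $C^{-1}\lambda^{-C}$ and $C\lambda^C$.

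Let $\mathfrak a(\xi)=1+\operatorname{dist}(|\xi|,[\lambda/3,6\lambda])$. For an operator $\mathcal B$, write $\mathcal B=\mathcal O(\varpi)$ if
$$
|\widehat{\mathcal Bg}|\le\mathfrak k*(\mathfrak a^N\varpi|\hat g|)
$$
for a fixed $N$ and a positive measure $\mathfrak k$ each of whose moments is bounded by a constant. Then $\mathcal O(\varpi)\mathcal O(\varpi')=\mathcal O(\varpi\varpi')$. Also $[\varphi,\mathcal O(\varpi)]=\mathcal O(\varpi\varpi')$ for a scalar multiplier with $|\nabla\varphi|\lesssim\varpi'$. By Young's inequality, temperate weights can be moved across such operators in $L^2$ estimates.

If $\xi$ or $\xi'$ lies outside $\mathcal A$, then $\mathfrak a(\xi')\langle\xi-\xi'\rangle\gtrsim\lambda+|\xi|+|\xi'|$. So polynomial losses are harmless there, and the kernel bounds below need only be checked for $\xi,\xi'\in\mathcal A$.

Let $K$ be a large constant and $M=A\,e^{-Km-K\gamma_0(t-T)}$. By (10), (13) and $r>2/3$,
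$$
|M(\xi)/M(\xi')-1|\le C_K\min\{1,\tau+\gamma(\xi')/\kappa\}\,e^{\psi(|\xi-\xi'|)/3}.
$$
We require $C_K\sqrt{\varepsilon_2}\le1$. All implied constants in Steps 2–5 are then independent of $K$. Define
$$
\mathbf G=MGM^{-1},\qquad\mathbf D_\pm=M(D_\pm+g_\pm)M^{-1}=\partial_t\pm\alpha\partial_x+K\gamma+\mathbf W_\pm .
$$
The bound on $M$ gives
$$
\mathbf G^{-1}=I+\mathcal O(\sqrt{\varepsilon_2})=G^{-1}+\mathcal O(\gamma/\kappa),\qquad\mathbf W_\pm=\mathcal O(\sqrt{\varepsilon_2}\,\kappa)=w_\pm\cdot\nabla+\mathcal O(\gamma). \tag{16}
$$
The bounds on $\mathbf G^{-1}$ hold without the factor $\mathfrak a^N$.

Put $u=Mh$, $\zeta_\pm=\mathbf D_\pm u$ and $\pi=M\nabla_tq$. Then
$$
\mathbf D_\mp\zeta_\pm+\mathbf G^{-1}\pi=M\mathcal R-M\mathcal Vh. \tag{17}
$$
Let $\mathcal N^2=\sum_\pm\|\gamma^{1/2}\zeta_\pm\|^2+\|\gamma^{3/2}u\|^2$.

We have $\mathfrak a=1$ on the Fourier support of $u$, and $\zeta_\pm=\mathbf W_\pm u$ off that support. The factors $\mathfrak a^N$ therefore only produce errors $C_j\lambda^{-j}\|u\|$, with $j$ arbitrary. These are $\lesssim\mathcal N$, and we omit them.

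**Step 3: magnetic tension.** Let $\omega=(1+(\kappa/20-|k|)_+)^{-1}$ and $\Omega=\gamma+\gamma_1\langle\kappa\rangle\omega$. We claim that
$$
\|\gamma^{1/2}\Omega u\|\lesssim\mathcal N. \tag{18}
$$
Take a $C/\kappa$-Lipschitz cutoff $\varphi(k)$, equal to $0$ for $|k|\le\kappa/80$ and to $1$ for $|k|\ge\kappa/40$. Then
$$
2\alpha\partial_x\varphi u=\varphi(\zeta_+-\zeta_-)-(\mathbf W_+-\mathbf W_-)\varphi u+\mathcal O(1)u .
$$
Estimate this with the weight $\varpi=\gamma^{1/2}\gamma_1$ and absorb the middle term by (16). We get $\kappa\|\varpi\varphi u\|\lesssim\|\varpi\zeta\|+\|\varpi u\|\lesssim\mathcal N$. Since $\langle\kappa\rangle\omega\lesssim1+\kappa\varphi$, (18) follows.

**Step 4: pressure.** Let $\mathbb Q$ be the multiplier projecting onto $(k,\eta-kt)$. Thus $\mathbb Qu=0$ and $\mathbb Q\pi=\pi$. Set
$$
\mathbf S_\pm=[\mathbb Q,\mathbf D_\pm]=-\partial_t\mathbb Q+[\mathbb Q,\mathbf W_\pm],\qquad\Sigma_0=\frac{\kappa}{\langle\kappa\rangle T},\qquad\Sigma=\Sigma_0+\omega^2\Sigma_1 .
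$$
We claim that
$$
\mathbf S_\pm=\mathcal O(\Sigma),\qquad[\mathbf D_+,\mathbf S_-]=\mathcal O(\langle\kappa\rangle\Sigma),\qquad M\mathcal Vh=\mathcal O(\Sigma_0)u. \tag{19}
$$

We have $|\mathbb Q-e_2\otimes e_2|\lesssim n$ and $|\partial_t\mathbb Q|+|\partial_t^2\mathbb Q|\lesssim n^2$. The operators $\mathbf W_\pm$ are diagonal, so they commute with $e_2\otimes e_2$. Hence the kernel of $\mathbf S_\pm$ is bounded by $\kappa(n(\xi)+n(\xi'))\,\mathfrak k(\xi-\xi')$.

If $\max(|k|,|k'|)\ge\kappa/20$, then $\omega(k')\gtrsim\langle k-k'\rangle^{-1}$, and (12) gives the bound $\omega^2\Sigma_1$. Otherwise (12) gives the bound $\kappa/T$. In this second case we also have $|\partial_t\mathbb Q|\lesssim T^{-2}$ and
$$
|\mathbb Q(\xi)-\mathbb Q(\xi')|\lesssim|k\eta'-k'\eta|/\lambda^2\lesssim|\xi-\xi'|/\lambda,
$$
which give the bound $1/T$. This proves the first claim.

The commutator $[\mathbf D_+-\mathbf W_+,\mathbf S_-]$ arises from $\mathbf S_-$ by differentiating $\mathbb Q$, $w_-$ or $g_-$. By the same kernel bound it is $\mathcal O(\kappa/T+\omega^2\Sigma_1)$. Also $[\mathbf W_+,\mathbf S_-]=\mathcal O(\kappa\Sigma)$. This proves the second claim.

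For the third, use $|\hat u_2|=n|\hat u|$ and $T^{-2}+n/T\lesssim\Sigma_0$.

Now apply $\mathbb Q$ to (17). Since $\mathbb Q\zeta_-=\mathbf S_-u$,
$$
\mathbb Q\mathbf G^{-1}\pi=\mathbb QM\mathcal R-\mathbb QM\mathcal Vh-\mathbf S_+\zeta_--\mathbf S_-\zeta_+-[\mathbf D_+,\mathbf S_-]u .
$$
By (16), a Neumann series inverts $\mathbb Q\mathbf G^{-1}$ on the range of $\mathbb Q$, in $L^2$ and in the two weighted spaces below. Thus $\pi=\pi^0+\pi^1$, with both terms in that range, and
$$
\|\pi^0\|\lesssim\|M\mathcal R\|,\qquad\|\varpi\pi^1\|\lesssim\|\varpi\Sigma\zeta\|+\|\varpi\langle\kappa\rangle\Sigma u\| .
$$
From $\omega\gtrsim\langle\kappa\rangle^{-1}$, (15) and $\kappa/T\le\gamma^2$, we have
$$
\Sigma\lesssim\omega\Sigma_1,\qquad\Sigma\lesssim\Omega,\qquad\langle\kappa\rangle\Sigma\lesssim\Omega^2 .
$$
So (18) gives $\|\varpi\pi^1\|\lesssim\mathcal N$ for $\varpi=\gamma^{1/2}\gamma_1/\Sigma_1$ and for $\varpi=\gamma^{1/2}/\Omega$. Using (15) again,
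$$
\|\gamma^{-1/2}(1-\chi)\pi^1\|+\kappa^{-1}\|\gamma^{1/2}\pi^1\|+\|\gamma^{1/2}\Omega^{-1}\pi^1\|\lesssim\mathcal N. \tag{20}
$$

**Step 5: energy.** Write $D_\pm=\partial_t+c_\pm\partial_1+w_{\pm,2}\partial_2$, where $c_\pm=\pm\alpha+w_{\pm,1}+tw_{\pm,2}$. Let $\phi=(c_++c_-)/(c_+-c_-)$. Then
$$
\sum_\pm(1\mp\phi)D_\pm=2\partial_t+\mathsf w\,\partial_2,
$$
and $\phi$, $\phi_t$, $T\mathsf w$ have $\|\cdot\|_{\psi/2}$ norm $\lesssim\varepsilon_2$. This combination nearly preserves the constraint. Indeed $\mathbb Q\partial_tu=-(\partial_t\mathbb Q)u$, and $\nabla_t\cdot u=0$ implies
$$
\mathbb Q(\mathsf w\,\partial_2u)=\mathbb Q\big[(\nabla_t\mathsf w\cdot u)e_2-(\partial_2\mathsf w)u\big],
$$
as one checks by taking the divergence. Both expressions are $\mathcal O(1)u$. Since $\mathbb Q\gamma u=0$ and $\chi\lesssim\gamma$, (16) gives
$$
\chi\,\mathbb Q\sum_\pm(1\mp\phi)\zeta_\pm=\mathcal O(\gamma)u. \tag{21}
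$$

Define self-adjoint operators and an energy by
$$
\mathsf H_\pm=G\mp\tfrac12(\chi\phi G+\phi G\chi),\qquad E=\sum_\pm\langle\mathsf H_\pm\zeta_\pm,\zeta_\pm\rangle+\|\gamma u\|^2 .
$$
By (14) and the hypotheses,
$$
\mathsf H_\pm=I+\mathcal O(\varepsilon_2)=G(1\mp\chi\phi)+\mathcal O(\gamma/\kappa),\qquad[D_\mp,\mathsf H_\pm]=\mathcal O(\gamma),\qquad[\mathbf D_+,\gamma]=\mathcal O(\gamma^2).
$$
Also $|\operatorname{div}w_\pm|\lesssim\gamma_0$ and $\Sigma_0\le\gamma^2$. Equation (17) and $\mathbf D_+u=\zeta_+$ therefore give
$$
\dot E+K\mathcal N^2\le C\mathcal N^2+CE^{1/2}\|M\mathcal R\|+2\Big|\Big\langle\mathbf G^{-1}\pi^1,\sum_\pm\mathsf H_\pm\zeta_\pm\Big\rangle\Big| .
$$
By (16) and (21), the last inner product equals
$$
\langle(1-\chi)\pi^1,\zeta_++\zeta_-\rangle+\langle\pi^1,\mathcal O(\gamma/\kappa)\zeta\rangle+\langle\pi^1,\mathcal O(\gamma)u\rangle .
$$
Each term is $\lesssim\mathcal N^2$, by the corresponding bound in (20) and, for the last term, (18). Fixing $K$ large, we obtain $\dot E\le CE^{1/2}\|M\mathcal R\|$.

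Finally, $\zeta_++\zeta_-=2Mh_t+(\mathbf W_++\mathbf W_-)u$. So $E^{1/2}$ and $\|M(h,h_t)\|$ agree up to factors $C\lambda^C$. Also $1\le A/M\le\exp(CK\gamma_0T)$. The proposition follows. ∎

## 4. The bootstrap

We treat both theorems together. Take data (2) with
$$
\varepsilon=\|(\mathcal X_0,\mathcal X_1,\alpha_0-\alpha)\|_{\mathcal G^{R,s_0}},\qquad T_*=c_0/\|\alpha_0-\alpha\|_{\mathcal G^{R,s_0}}\in(0,\infty].
$$
We show that the solution exists on $[0,T_*)$. For isomagnetic data, $T_*=\infty$.

Fix $s\in(r,s_0)$, and then $\theta,\delta>0$ with
$$
3\theta^{1-s}\le\tfrac14,\qquad2^\delta\le1+\theta,\qquad\beta:=\frac{\delta}{s-r}\le\frac1{32}.
$$
We then choose, in this order, $c_0$ small, $T_0$ large, $C_*$ large and $\varepsilon_0$ small. Put $\varepsilon_1=C_*\varepsilon$. In Sections 4–6, implied constants do not depend on these last choices.

Let $\varrho(t)=e^{-t/T_*}$, and set
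$$
\psi_t(\nu)=\varrho(t)\max(\nu^r,t^{-\delta}\nu^s),\qquad\|g\|_*=\|g\|_{\varrho(t)\nu^r}.
$$
The two powers in $\psi_t$ cross at $\nu=t^\beta$. Assume that on $[T_0,t_1]$, where $2T_0\le t_1<T_*$,
$$
\|\langle\nabla\rangle F_1\|_*\le\varepsilon_1t^{-5/2}, \tag{B1}
$$
$$
\|\mathbf 1_{|\xi|>\lambda}(\mathcal X,\mathcal X_t)\|_2\le\varepsilon_1e^{-\psi_t(\lambda)}\quad\text{for all }\lambda\ge t^\beta. \tag{B2}
$$
By Section 2.3, both hold on $[T_0,2T_0]$ with $\varepsilon_1/2$ in place of $\varepsilon_1$. Since $s<s_0$, the best constants in them depend continuously on $t$. It suffices to improve both by a factor $1/2$ on $[2T_0,t_1]$.

### 4.1 First consequences

We have $D_\mp(D_\pm f)=F_1$ and $\partial_t(\bar f-t\bar f_t)=-t\bar F_1$. Apply Lemma 3(a) and (5) to $D_\pm f$ and its first derivatives. The decrease of $\varrho$ absorbs the terms containing $\alpha_0-\alpha$, because $c_0$ is small. Thus (B1) gives
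$$
\|\langle\nabla\rangle(f_t,\ f_a,\ \bar f-t\bar f_t)\|_*\lesssim\varepsilon_1,\qquad\|\langle\nabla\rangle f\|_*\lesssim\varepsilon_1t. \tag{22}
$$

Let $\ell=t^{2\beta}$. For $\nu\ge\ell$ we have $\psi_t(\nu)\ge t^\delta\varrho\,\nu^r$. So (B2) implies
$$
\|\langle\nabla\rangle g\|_*\lesssim\ell\|g\|_*+\varepsilon_1t^{-10} \tag{23}
$$
for $g=Y,Y_t$ and their first derivatives in $(a,b)$.

For any $g$ we have $X^1_bg_a=X^1_ag_b-\{X^1,g\}$ and $\bar g=\overline{X^1_ag}-\overline{f_ag}$. By (22), $X^1_b/t$ is close to $1$ in the algebra. Hence, for $g$ satisfying (23),
$$
\|g_a\|_*\lesssim\frac{\|\{X^1,g\}\|_*+\|g_b\|_*}{t},\qquad\|g\|_*\lesssim\frac{\|\{X^1,g\}\|_*}{t}+\|\overline{X^1_ag}\|_*+\varepsilon_1t^{-10}. \tag{24}
$$
Apply this to (7), and then to its time derivative,
$$
\{X^1,Y_t\}=-f_{at}-\{X^1_t,Y\},\qquad\overline{X^1_aY_t}=-\overline{f_{at}Y}.
$$
We obtain
$$
\|(Y,Y_t)\|_*\lesssim\varepsilon_1/t. \tag{25}
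$$

### 4.2 Mean-flow coordinates and the pressure

Fix $T\ge T_0$ with $2T\le t_1$, and put $\psi=\psi_{2T}$. Write $g=O(T^j)$ if $\|g\|_{c\psi}\lesssim\varepsilon_1T^j$ on $[T,2T]$, for a constant $c\in(1-\theta/2,1)$. Note that this notation includes the factor $\varepsilon_1$.

We start with $c$ very close to $1$. A spatial derivative lowers $c$ by an arbitrarily small fixed amount. By Lemma 3, so does composition with a map $\mathrm{id}+O(1)$ or its inverse. Only finitely many such operations are used.

Let $U(b)=b+\bar f_t(T,b)$ and $f_1=X^1-a-tU(b)$. Use (B1), (22) and (25) for $|\xi|\le(2T)^\beta$, and (B2) for higher frequencies. This gives
$$
\partial_t^jf_1=O(1),\qquad\partial_t^jY=O(T^{-1})\quad(j=0,1),\qquad\partial_t\bar f_1=O(T^{-1}). \tag{26}
$$

Introduce the coordinates $(x',y')=(x-tU(y),U(y))$. They are related to the labels by
$$
\Phi=\big(X^1-tU(X^2),\ U(X^2)\big).
$$
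Let $\nabla_t=(\partial_1,\partial_2)$ now refer to $(x',y')$. The physical gradient becomes $(\partial_1,\rho\,\partial_2)$, where $\rho=U'\circ U^{-1}=1+O(1)$. Put $G=\operatorname{diag}(\rho,\rho^{-1})$.

**Lemma 5.** We have $\Phi=\mathrm{id}+O(1)$, and $\Phi_a-e_1,\ \Phi_t,\ \Phi_{tt}=O(T^{-1})$. The pressure, suitably normalized, and its physical derivatives satisfy, in the labels and in $(x',y')$,
$$
P_x=O(T^{-3}),\qquad P,\ P_y,\ P_{xx},\ P_{xy}=O(T^{-2}),\qquad P_{yy}=O(T^{-1}). \tag{27}
$$
In the coordinates $(x',y')$,
$$
D_\pm=\partial_t\pm\alpha\partial_{x'}+w_\pm\cdot\nabla,\qquad T\|(w_\pm,\partial_tw_\pm)\|_{c\psi}\lesssim\varepsilon_1+c_0. \tag{28}
$$

*Proof.* Let $N=f_1-tU'(b)Y$. The identities (7) give
$$
N_a=(\partial_bf_1)Y_a-X^1_aY_b,\qquad\bar Y=-\overline{N_aY},\qquad\bar N=\bar f_1+tU'\,\overline{N_aY}.
$$
So $N-\bar f_1=O(T^{-1})$. By Taylor's formula,
$$
U(X^2)=U+U'Y+Y^2\int_0^1(1-\vartheta)U''(b+\vartheta Y)\,d\vartheta .
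$$
Hence
$$
\partial_t^j\big[\Phi-(a+\bar f_1,\,U(b))\big]=O(T^{-1}) \tag{29}
$$
for $j=0,1$. The same formulas give (29) for $j=2$ once the first two bounds in (26) are known for $j=2$.

By (26), $S=O(T^{-1})$. In the new coordinates, $\Delta P=S$ reads $\nabla_t\cdot(G^{-1}\nabla_tP)=S/\rho$. On the modes $k\ne0$, this is
$$
\nabla_tP_{\ne}=\mathbb Q(I-G^{-1})\nabla_tP_{\ne}+\nabla_t\Delta_t^{-1}(S/\rho)_{\ne},\qquad \Delta_t=\nabla_t\cdot\nabla_t .
$$
For $k\neq0$ we have $|(k,\eta-kt)|^{-1}\lesssim\langle\xi\rangle/t$. A Neumann series therefore gives $\nabla_tP_{\ne}=O(T^{-2})$, and then $P_{\ne}=O(T^{-3})$.

Averaging the vertical momentum equation shows that the $x$-average of $P+V_2^2-B_2^2$ is constant in $y$. We normalize it to zero. The $x$-average of $P$ is then $O(T^{-2})$ by (26). This proves (27).

Now $F=O(T^{-2})$, so (6) gives (26) for $j=2$, together with $\partial_t^2\bar f_1=O(T^{-2})$. The bounds on $\Phi$ follow from (29). Finally, $w_\pm\circ\Phi=\Phi_t\pm(\alpha_0\Phi_a-\alpha e_1)$ and $\|\alpha_0-\alpha\|_\psi\lesssim c_0/T$. This gives (28). ∎

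## 5. Improvement of (B1)

Let $t\in[2T_0,t_1]$. By (27) with $T=t/2$, both $F_1$ and $F_2$ satisfy (23). From (22), (23) and (25),
$$
\|S\|_*\lesssim\varepsilon_1\ell^2/t,\qquad\|\{X^2,g\}\|_*\lesssim\|g_a\|_*+\ell t^{-1}\|g_b\|_* .
$$
So (9) and (B1) give $\|\{X^1,F_2\}\|_*\lesssim\varepsilon_1\ell^2/t$ and $\|\overline{X^1_aF_2}\|_*\lesssim\varepsilon_1\ell/t$. By (23) and (24),
$$
\|F_2\|_*\lesssim\varepsilon_1\ell\,t^{-1},\qquad\|\partial_aF_2\|_*\lesssim\varepsilon_1\ell^2t^{-2},\qquad\|\{X^2,F_2\}\|_*\lesssim\varepsilon_1\ell^3t^{-2}.
$$
Then (8) and (24) give $\|F_1\|_*\lesssim\varepsilon_1\ell^3t^{-3}$. Therefore, for $T_0$ large,
$$
\|\langle\nabla\rangle F_1\|_*\le C\varepsilon_1\ell^4t^{-3}\le C\varepsilon_1t^{-11/4}\le\tfrac12\varepsilon_1t^{-5/2}.
$$

## 6. Improvement of (B2)

We work on $[T,2T]$ and improve (B2) at time $2T$. Fix $\lambda\ge(2T)^\beta$, and set
$$
\sigma=\varrho(2T)(2T)^{-\delta},\qquad L=\sigma\lambda^s=\psi(\lambda)\ge\lambda^r/3,\qquad\mu=(1-\theta)\lambda,\qquad\tau=3L/\lambda,
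$$
$$
A(\xi)=\exp\big(\tau\min\{(|\xi|-\mu)_+,\ \theta\lambda\}\big).
$$
Thus $A=1$ for $|\xi|\le\mu$, and $A=e^{3\theta L}$ for $|\xi|\ge\lambda$. Condition (10) holds because
$$
\tau\min(\nu,\theta\lambda)\le3\theta^{1-s}\sigma\nu^s\le\tfrac14\sigma\nu^s. \tag{30}
$$

Below, $o(L)$ denotes a quantity whose ratio to $L$ can be made arbitrarily small, uniformly in $T$ and $\lambda$, by taking $c_0,\varepsilon_1$ small and $T_0$ large. Powers of $T$ and $\lambda$ are $e^{o(L)}$. So is the growth factor in Proposition 4 when $\varepsilon_2=C(\varepsilon_1+c_0)$.

Let $\mathfrak e=\varepsilon_1e^{(3\theta-2^\delta)L}$. Call $g$ *small* if $g=O(T^C)$ and $\|Ag\|_2\le e^{o(L)}\mathfrak e$. Let $H=\mathbf 1_{|\xi|>\mu}$, acting in the labels, and let $\Xi=H\mathcal X$. We will show that $\Xi$ and $\Xi_t$ are small.

**Step 1: rules.** Let $g=O(T^C)$. Since $c\sigma\mu^s\ge(1-\frac32\theta)L\ge(2^\delta-3\theta)L$ and $c\,4^s\ge2$,
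$$
\|\mathbf 1_{|\xi|>\mu}g\|_2\le e^{o(L)}\mathfrak e,\qquad\mathbf 1_{|\xi|>4\lambda}g\ \text{ is small}. \tag{31}
$$
Hence spatial derivatives of small functions are small. By (10), smallness is also preserved under multiplication by functions with $\|\cdot\|_{c\psi}\lesssim T^C$.

It is preserved under composition with $\Phi^{\pm1}$ too. Indeed $A(\xi)=A(\xi')$ unless $|\xi'|\le\lambda+|\xi-\xi'|$, so
$$
|\xi'|\,|A(\xi)/A(\xi')-1|\lesssim\tau\lambda\,\langle\xi-\xi'\rangle^2e^{\psi(|\xi-\xi'|)/4}.
$$
The transport equation of Lemma 3(c) therefore increases $\|Ag\|_2$ by a factor at most $e^{C\varepsilon_1(1+\tau\lambda)}=e^{o(L)}$.

**Step 2: data.** By (22), (25) and (B2), for every $\nu>0$,
$$
\|\mathbf 1_{|\xi|>\nu}(\mathcal X,\mathcal X_t)(T)\|_2\lesssim T\varepsilon_1e^{-\psi_T(\nu)}\le T\varepsilon_1e^{-2^\delta\sigma\nu^s}.
$$
The function $\tau(\nu-\mu)-2^\delta\sigma\nu^s$ increases on $[\mu,\lambda]$. Summing over unit shells shows that $(\Xi,\Xi_t)(T)$ is small.

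**Step 3: linearization.** For $g_1,g_2=O(T^C)$, we claim that
$$
\mathcal E(g_1,g_2)=H\{g_1,g_2\}-\{Hg_1,g_2\}-\{g_1,Hg_2\}
$$
is small. By Young's inequality, it suffices to show that
$$
c\sigma(|\xi_1|^s+|\xi_2|^s)\ge c\sigma\mu^s+\log A(\xi_1+\xi_2)
$$
whenever $H(\xi_1+\xi_2)\ne H(\xi_1)+H(\xi_2)$. There are three cases.

- If $|\xi_1+\xi_2|\le\mu$, then $A=1$ and one input frequency exceeds $\mu$.
- If both inputs exceed $\mu$, use $c\sigma\mu^s\ge3\theta L$.
- Otherwise both inputs are at most $\mu$, and $|\xi_1+\xi_2|=\mu+\nu$ with $\nu>0$. Concavity gives $|\xi_1|^s+|\xi_2|^s\ge\mu^s+\nu^s$, and (30) applies.

The same proof works for products in place of brackets. Moreover $H(\alpha_0^2-\alpha^2)$ is small, because $s_0>s$. So $[H,\Box]\mathcal X$ is small.

Apply $H$ to (6). With physical derivatives, we get
$$
\Box\Xi+\nabla(Hp)+(\{p,\Xi_2\},\{\Xi_1,p\})=\text{small},\qquad\operatorname{div}\Xi=-\mathcal E(f,Y).
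$$
Since $\partial_t^j\mathcal X=O(T)$ for $j\le2$, the divergence is small together with two time derivatives. Next,
$$
(\{p,\Xi_2\},\{\Xi_1,p\})=\nabla P\operatorname{div}\Xi-\nabla(\Xi\cdot\nabla P)+(\nabla^2P)\Xi .
$$
With $\tilde q=Hp-\Xi\cdot\nabla P$, we arrive at the displacement equation
$$
\Box\Xi+\nabla\tilde q+(\nabla^2P)\Xi=\text{small}. \tag{32}
$$

**Step 4: application of Proposition 4.** Pass to the coordinates $(x',y')$ and write $\Xi=J\tilde h$, where $J=\operatorname{diag}(\rho,1)$. Multiplying (32) by $J^{-1}$ gives the first equation of (11) for $(\tilde h,\tilde q)$, with a small right side and
$$
g_\pm=J^{-1}(D_\pm J),\qquad\mathcal V=J^{-1}(\nabla^2P)J .
$$
The operators $D_\pm+g_\pm=J^{-1}D_\pm J$ commute. By Lemma 5, the coefficients satisfy the hypotheses of Proposition 4 with $\varepsilon_2=C(\varepsilon_1+c_0)$. Also $\nabla_t\cdot\tilde h=\rho^{-1}\operatorname{div}\Xi$.

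Let $\Pi=\mathbf 1_{\lambda/2\le|\xi|\le4\lambda}$, $\ h=\Pi(I-\mathbb Q)\tilde h$ and $q=\Pi\tilde q$. Then
$$
\tilde h-h=(I-\Pi)\tilde h+\Pi\nabla_t\Delta_t^{-1}(\rho^{-1}\operatorname{div}\Xi)
$$
is small together with two time derivatives, and $\tilde q-q$ is small. For the last term in the display, this follows from Step 3. For frequencies above $4\lambda$, it follows from (31).

For frequencies below $\lambda/2$ we have $A=1$. The functions $\partial_t^j\tilde h$ and $\tilde q$ are linear expressions in $Hp$ and derivatives of $H\mathcal X$, with bounded coefficients. So their $L^2$ norms are at most $e^{o(L)}\mathfrak e$, again by (31).

Thus $(h,q)$ solves (11) with small $\mathcal R$ and small data. Proposition 4 shows that $h$ and $h_t$ are small. Hence so are $\Xi$ and $\Xi_t$, and
$$
\|\mathbf 1_{|\xi|>\lambda}(\mathcal X,\mathcal X_t)(2T)\|_2\le e^{-3\theta L+o(L)}\mathfrak e=\varepsilon_1e^{-2^\delta L+o(L)}\le\tfrac12\varepsilon_1e^{-L}.
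$$
This closes the bootstrap.

## 7. Proofs of the theorems

By (22) and (25), $\nabla V$ and $\nabla B$ stay bounded on bounded subintervals of $[0,T_*)$. So the solution exists on $[0,T_*)$. We have
$$
(V-ye_1)\circ X=(f_t-Y,\ Y_t),\qquad(B-\alpha e_1)\circ X=(\alpha_0-\alpha+\alpha_0f_a,\ \alpha_0Y_a).
$$
Since $X$ preserves area, (22), (26) and (27) give (3) on $[0,T_*)$. From now on, $O(\cdot)$ has its usual meaning.

### Proof of Theorem 1

Here $T_*=\infty$, so global existence and part 1 are proved.

By (27), $f_{tt}-\alpha^2f_{aa}=F_1=O(\varepsilon\langle t\rangle^{-3})$ in $\mathcal G^{1/4,r}$. Define $f_\infty$ by
$$
\hat f-\hat f_\infty=\int_t^\infty\frac{\sin(\alpha k(t'-t))}{\alpha k}\,\hat F_1(t')\,dt',
$$
with the kernel $t'-t$ when $k=0$. Then $f_\infty$ is a free wave, and part 2 follows from this formula and (25).

For a vector field with components $Z_i$ in the labels, $\operatorname{curl}Z=\{Z_2,X^2\}-\{X^1,Z_1\}$. Since $X^1_b=t(1+u_\infty')+O(\varepsilon)$, we get in $L^2$
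$$
(\operatorname{curl}V+1,\ \operatorname{curl}B)\circ X=t(1+u_\infty')\,(\partial_t\partial_af_\infty,\ \alpha\partial_a^2f_\infty)+O(\varepsilon).
$$
This gives the asymptotics in part 3, with
$$
\mathfrak c^2=2\alpha^2\int(1+u_\infty')^2\big(|\partial_a^2f_+|^2+|\partial_a^2f_-|^2\big)\,da\,db .
$$

It remains to decide when $\mathfrak c=0$. We have $\overline{X_a\cdot F}=0$, and the physical divergence of $\mathcal X_t=V\circ X-be_1$ is $Y_a$. So (6) yields three exact identities:
$$
\partial_t\big(\bar f_t+\overline{\mathcal X_t\cdot\mathcal X_a}\big)=0,\qquad\bar f_{tt}=\partial_b\overline{pY_a},\qquad\frac12\frac d{dt}\int\big(|\mathcal X_t|^2+\alpha^2|\mathcal X_a|^2\big)=\int pY_a .
$$
Suppose $\mathfrak c=0$ and $\overline{\mathcal X_1\cdot\partial_a\mathcal X_0}=0$. Then $\mathcal X_a\to0$ and $\mathcal X_t\to(u_\infty,0)$ in $L^2\cap L^\infty$. The first identity gives $u_\infty=\bar f_t(0)$.

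By (26) and (27), the integral $I(b)=\int_0^\infty\overline{pY_a}\,dt$ converges in $L^1\cap H^1$. The second identity gives $I'=0$, so $I=0$. The third then gives
$$
\|\mathcal X_1\|_2^2+\alpha^2\|\partial_a\mathcal X_0\|_2^2=\|\bar f_t(0)\|_2^2 .
$$
But $(\bar f_t(0),0)$ is an orthogonal projection of $\mathcal X_1$. Hence $\partial_a\mathcal X_0=0$ and $\mathcal X_1=(\bar f_t(0),0)$, and the solution is a steady shear flow. ∎

### Proof of Theorem 2

We put the data in the form (2). Write $B_{in}=\alpha(\partial_y\jmath,-\partial_x\jmath)$, where
$$
\jmath=y+\varphi,\qquad\varphi=-\alpha^{-1}\partial_x^{-1}B_{in,2}.
$$
The function $\varphi$ has zero $x$-average. All bounds below hold in $\mathcal G^{R/2,s_0}$, by Lemma 3, and bars now denote $x$-averages.

Solve for $y=\jmath+h(x,\jmath)$. Then $h=-\varphi(x,\jmath+h)=O(\varepsilon)$. Since $\bar\varphi=0$,
$$
\bar h=-\overline{h\int_0^1\varphi_y(x,\jmath+\vartheta h)\,d\vartheta}=O(\varepsilon^2).
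$$
Define action–angle labels by
$$
b=\jmath+\bar h(\jmath),\qquad a=x+\frac{\partial_x^{-1}(\partial_\jmath h-\bar h')}{1+\bar h'} .
$$
Then $da\wedge db=(1+\partial_\jmath h)\,dx\wedge d\jmath=dx\wedge dy$. So $X_0:(a,b)\mapsto(x,y)$ preserves area, and $\mathcal X_0,\mathcal X_1=O(\varepsilon)$.

The field $B_{in}$ is the Hamiltonian field of $\alpha\jmath$, which is a function of $b$ alone. Thus (2) holds with $\alpha_0=\alpha\,d\jmath/db=\alpha+O(\varepsilon^2)$. Sections 4–6, with $R/2$ in place of $R$, give existence and (3) up to $T_*\gtrsim\varepsilon^{-2}$. ∎
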